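\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{algorithm,algpseudocode}
\usepackage{natbib}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newtheorem{property}{Property}

\newcommand{\bigO}{\mathcal{O}}
\newcommand{\opt}{\mathrm{opt}}
\newcommand{\net}{\mathrm{net}}
\newcommand{\st}{\mathrm{st}}
\newcommand{\sh}{\mathrm{sh}}
\newcommand{\EE}{\mathbb{E}}

\title{Constant-Factor Approximation Algorithms for the\\ Buy-at-Bulk Facility Location Problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The buy-at-bulk facility location problem combines two basic decisions in logistics and telecommunications: where to open facilities, and how to connect customers to them when transport has economies of scale. One opens facilities and installs cables of $K$ given types so that all demand can reach an open facility, at minimum total cost. For $n$ customers in a general metric, the best ratios we know of are $\bigO(\log n)$ (FOCS 2000) and $\bigO(K)$ (Oper.\ Res.\ 2006), which leaves open whether a constant ratio is possible. We show that it is, by giving a randomized $25.4$-approximation algorithm for arbitrary $K$. The algorithm uses the components formed by short edges to assign charges to the customers before any facility is chosen. These charges estimate the cable cost of every facility set, so a single facility location instance serves all cable types. We also give a deterministic $51$-approximation algorithm, which bounds the integrality gap of a natural linear program, and a constant ratio when the open facilities must satisfy a cardinality or matroid constraint.
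\end{abstract}

\section{Introduction}
In the uncapacitated facility location problem (UFLP), each unit of demand pays for its own trip to an open facility. In many networks, however, demand travels on shared cables or trucks, and a larger carrier is cheaper per unit of capacity. The single-sink buy-at-bulk problem (SSBBP) models this effect when the destination is fixed in advance. Both problems have long had constant-factor approximation algorithms.

The buy-at-bulk facility location problem (BBFLP), also called $K$-cable facility location, asks for both decisions at once \citep{MMP08,RS06}. Its input is a metric space containing $n$ customers with demands and a set of candidate sites with opening costs, together with $K$ cable types. Each type has a capacity and a price per unit length. We must open some sites and install enough cables to carry all demand to them. The objective is the opening cost plus the cable cost.

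This paper asks whether the BBFLP has an approximation ratio independent of $n$ and $K$. We call a polynomial-time algorithm a $\rho$-approximation algorithm if it always returns a feasible solution whose cost is within a factor $\rho$ of the optimum. If the algorithm is randomized, the bound refers to the expected cost.

\subsection{Related Work}

\paragraph{The UFLP and the SSBBP.}
The first constant ratio for the UFLP is due to \citet{STA97}, and \citet{Li13} reached $1.488$. \citet{GK99} ruled out ratios below $1.463$ under a standard complexity assumption, and this bound carries over to the BBFLP.

For the SSBBP, \citet{GMM09} obtained the first constant ratio, and \citet{Tal02} proved a constant integrality gap. \citet{GKR03} introduced an algorithm based on random sampling. Its ratio was lowered to $24.92$ by \citet{GI06} and to $20.41$ by \citet{GR10}. \citet{GP12} combined rent-or-buy solutions into one tree that is nearly optimal for every concave cost function. These results assume that all edges offer the same cable types. An opening cost acts as an edge to the sink whose price ignores its load, so they do not cover the BBFLP.

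\paragraph{The BBFLP.}
\citet{MMP08} gave a randomized $\bigO(\log n)$-approximation algorithm through the more general cost-distance problem, and \citet{CKN01} derandomized it. \citet{RS06} gave a constant ratio for one cable type, a case they called capacitated-cable facility location, and a ratio of $\bigO(K)$ in general. \citet{FRSS19} proved an $\bigO(K)$ bound on the integrality gap of a flow-based linear program (LP). They obtained a constant bound only for the \emph{connected} variant, in which the open facilities must also be joined by a core network.

More recently, \citet{NV26} studied the BBFLP on trees, and \citet{ZX26} obtained a constant ratio for capacitated-cable facility location with hard facility capacities. We are not aware of any improvement on $\bigO(\min\{K,\log n\})$ for the BBFLP in general metrics. As in \citet{RS06}, our facilities have no capacities.

\paragraph{Problems with a bounded number of depots.}
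For one cable type, \citet{RS06} also considered a bound on the number of open facilities, and gave an algorithm that may exceed this bound. \citet{GN16} respected the bound in the closely related problem of locating depots for identical vehicles.

\citet{ZSX26} studied split delivery routing from $k$ given depots. Their main tool is the \emph{threshold graph}, which consists of all edges of cost at most $\tau$. Its components can be computed without knowing an optimal solution. They can nevertheless be compared with any solution, by deleting the long edges of that solution and counting the pieces. For a suitable $\tau$ there are only $\bigO(k/\varepsilon)$ components, and enumerating their partitions gives fixed-parameter approximation algorithms.

\subsection{Our Results}
The main result is a randomized $25.4$-approximation algorithm for the BBFLP, called \textsc{Alg.1} (Theorem~\ref{thm:main}). The number of cable types is part of the input, and all numbers may be given in binary.

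Algorithms for the SSBBP aggregate demand in layers, one for each cable type. If each layer opens its own facilities, the opening cost may be paid $K$ times. We avoid this by applying the threshold comparison of \citet{ZSX26} at all thresholds simultaneously. Each component of each threshold graph gets one representative, and the representative is charged while it is farther than $\tau$ from the open facilities. The representatives do not depend on the facilities, and the total charge is within a factor $2$ of the cheapest connection to \emph{any} facility set (Lemma~\ref{lem:threshold}). No enumeration of partitions is needed. The charges of all layers add up to one instance of the UFLP with penalties.

Since this reduction works for every facility set, it also handles side constraints. In particular, it gives a constant ratio when the open facilities must be independent in a matroid (Theorem~\ref{thm:matroid}). This includes a hard bound on their number.

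Finally, we give a deterministic algorithm, \textsc{Alg.2}, whose solution costs at most $51$ times the value of a natural LP relaxation (Theorem~\ref{thm:det}). The integrality gap of this relaxation is therefore bounded independently of $K$.

Several ingredients are borrowed. Charging a vertex for its parent edge in a minimum spanning tree is the rule of \citet{Bird76}. The sampling and aggregation steps adapt those of \citet{GKR03} and \citet{GI06}, and the view of each layer as a rent-or-buy problem follows \citet{GP12}. Randomly shifted geometric grids appear in \citet{GKl98}, and a randomized choice of cable types in \citet{GR10}. The facility rounding follows \citet{STA97} and \citet{CS03}, and the derandomization follows \citet{vZ11}. What we add is an estimate of the network cost that is fixed before the facilities are chosen.

\section{Preliminaries}\label{sec:pre}
An instance consists of a complete graph $G=(V,E)$ with a metric cost function $c$, a nonempty customer set $J\subseteq V$, and a nonempty set of sites $D\subseteq V$. Customer $v$ has demand $q_v>0$, and site $u$ has opening cost $f_u\geq0$. Cable type $j\in\{1,\dots,K\}$ has capacity $Q_j>0$ and price $\sigma_j>0$ per unit length. We write $\delta_j=\sigma_j/Q_j$. All numbers are rational. An instance on an arbitrary connected graph reduces to this form by taking shortest-path distances.

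\begin{definition}[The BBFLP]
A \emph{network} for a nonempty set $O\subseteq D$ places a nonnegative integer number of cables of each type on each edge, so that all customers can simultaneously send their demands to $O$ within the installed capacities. Demands may be split. A cable of type $j$ on edge $e$ costs $\sigma_jc(e)$. The task is to find a set $O$ and a network for $O$ that minimize $f(O)=\sum_{u\in O}f_u$ plus the cost of the cables.
\end{definition}

Let $\opt$ be the optimal value, and let $\net(O)$ be the minimum cost of a network for $O$. Some papers instead charge $\min_j(\sigma_j+\delta_jx)$ per unit length for a load $x>0$. This function is nondecreasing and subadditive, is at least $\min_j\sigma_j\lceil x/Q_j\rceil$, and is at most $2\sigma_j$ at $x=Q_j$. Hence the two price models differ by a factor of at most $2$.

For $X\subseteq V$, let $c(v,X)=\min_{u\in X}c(v,u)$, with $c(v,\emptyset)=\infty$. For an edge set $H$, let $c(H)$ be its total cost, and for $x\in\mathbb{R}^E$ let $c(x)=\sum_ec(e)x_e$. We write $\partial W$ for the set of edges with exactly one end in $W$, and $a^+=\max\{a,0\}$. An edge set \emph{connects $S$ to $O$} if it contains a path, possibly trivial, from each vertex of $S$ to some vertex of $O$. The minimum cost of such an edge set is $\st(S,O)$.

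For $\tau\geq0$, the threshold graph $G_\tau[S]$ has vertex set $S$ and contains the edges of $G[S]$ of cost at most $\tau$. For each nonempty $S$, fix a minimum spanning tree of $G[S]$ and root it at an arbitrary vertex. Let $\ell_S(v)$ be the cost of the edge from $v$ to its parent, and let $\ell_S(v)=\infty$ for the root.

\begin{property}\label{prop:rep}
For every $\tau\geq0$, each component of $G_\tau[S]$ contains exactly one vertex $v$ with $\ell_S(v)>\tau$. Moreover, $\ell_S(v)\geq c(v,S\setminus\{v\})$ for all $v\in S$.
\end{property}
\begin{proof}
Deleting the edges of cost more than $\tau$ from a minimum spanning tree leaves one subtree for each component of $G_\tau[S]$. In each subtree, the vertex closest to the root is the only one with $\ell_S(v)>\tau$. The second statement is immediate from the definition.
\end{proof}

Section~\ref{sec:rand} develops \textsc{Alg.1} and applies it to matroid constraints. Section~\ref{sec:det} treats the LP relaxation and \textsc{Alg.2}.

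\section{A Randomized Approximation Algorithm for the BBFLP}\label{sec:rand}

\subsection{The Algorithm}
\textsc{Alg.1} has three steps. It selects a list of cable types, builds a function $\Phi(O)$ that estimates $\net(O)$, and approximately minimizes $f(O)+\Phi(O)$. The cables are installed only after $O$ has been fixed.

\subsubsection{The Cable Lists}
Given $s,t>0$, round each $\sigma_j$ up to the nearest value $\bar\sigma_j$ in $\{s\cdot3^h\mid h\in\mathbb{Z}\}$. Likewise, round each $\delta_j$ up to the nearest value $\bar\delta_j$ in $\{t\cdot4^h\mid h\in\mathbb{Z}\}$. While two remaining types $j\neq j'$ satisfy $\bar\sigma_j\leq\bar\sigma_{j'}$ and $\bar\delta_j\leq\bar\delta_{j'}$, take the lexicographically first such pair and delete $j'$. The surviving types, in increasing order of $\bar\sigma$, form a \emph{list}. Let $\mathcal{L}$ be the set of at most $K^2$ lists obtained with $s\in\{\sigma_1,\dots,\sigma_K\}$ and $t\in\{\delta_1,\dots,\delta_K\}$.

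Consider a list with $k$ types, and let $Q_{(i)},\sigma_{(i)},\delta_{(i)}$ be the data of its $i$-th type. The list defines $k+1$ \emph{levels}. Level $i$ has a buying price $b_i$ and a renting price $r_i$, where
\[
b_i=\sigma_{(i)}\ \ (1\leq i\leq k),\qquad r_i=\delta_{(i-1)}+\delta_{(i)}\ \ (2\leq i\leq k),\qquad r_{k+1}=\delta_{(k)},\qquad b_{k+1}=r_1=\infty.
\]
For each of the $K$ original types $j$, let
\[
U_j=\sum_{i=1}^{k+1}\min\{b_i,\,r_iQ_j\}.
\]

\subsubsection{The Cost Estimate}
Let $S_1=J$ and $S_{k+1}=\emptyset$. For $2\leq i\leq k$, let $p_i=r_i/b_i$, and put each customer $v$ into $S_i$ independently with probability $\min\{1,p_iq_v\}$. For nonempty $O\subseteq D$, define
\[
\sh(S,O)=\sum_{v\in S}\min\{\ell_S(v),\,c(v,O)\}
\]
and
\begin{equation}\label{eq:phi}
\Phi(O)=\sum_{i=1}^{k}b_i\,\sh(S_i,O)+\sum_{i=2}^{k+1}r_i\sum_{v\in J}q_v\min\{c(v,S_i),\,c(v,O)\}.
\end{equation}
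We call the two summands with index $i$ the \emph{buying part} and the \emph{renting part} of level $i$.

The function $\Phi$ is a sum of $\bigO(Kn)$ terms of the form $\omega\min\{\kappa,c(v,O)\}$. In each term, the customer $v$, the weight $\omega$ and the cap $\kappa\in[0,\infty]$ are independent of $O$. Thus, minimizing $f(O)+\Phi(O)$ is an instance of the UFLP with penalties.

We extend $\Phi$ to vectors $y\in\mathbb{R}^D_{\geq0}$ with $y(D)\geq1$. Let $N(v,\tau)=\{u\in D\mid c(v,u)\leq\tau\}$, and let
\[
g_v(\kappa,y)=\int_0^\kappa\bigl(1-y(N(v,\tau))\bigr)^+\,d\tau .
\]
Let $\widehat\Phi(y)$ be obtained from \eqref{eq:phi} by replacing each $\min\{\kappa,c(v,O)\}$ with $g_v(\kappa,y)$. If $y$ is the indicator vector of $O$, then $\widehat\Phi(y)=\Phi(O)$. For each $v$, the set $N(v,\tau)$ takes at most $|D|+1$ values, and the integrand vanishes once $N(v,\tau)=D$. So $\widehat\Phi$ plus a nonnegative linear function can be minimized by an LP of polynomial size.

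\subsubsection{The Solution Construction}
Two sub-algorithms turn a vector $y$ into a solution.

\paragraph{Opening the facilities.}
The sub-algorithm \textsc{Open} computes for each customer the radius $\rho_v=\min\{\tau\mid y(N(v,\tau))\geq1/2\}$. It scans the customers in nondecreasing order of radius, and selects $v$ if $N(v,\rho_v)$ is disjoint from the corresponding sets of all customers selected earlier. Let $O_1$ contain a cheapest site of $N(v,\rho_v)$ for each selected $v$.

Let $O_2$ contain each site $u$ independently with probability $\min\{1,10y_u\}$. \textsc{Open} fixes these choices one at a time, so that the conditional expectation of $f(O_2)+\Phi(O_1\cup O_2)$ never increases. It returns $O=O_1\cup O_2$.

\paragraph{Installing the cables.}
The sub-algorithm \textsc{Install} first builds a forest $H_i$ for each $i\leq k$. Every $v\in S_i\setminus O$ takes its parent edge in the spanning tree of $S_i$ if $\ell_{S_i}(v)<c(v,O)$, and otherwise takes an edge to a nearest vertex of $O$. Following these edges from any vertex leads to $O$. So $H_i$ is a forest rooted at $O$ that connects $S_i$ to $O$, and
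\begin{equation}\label{eq:forest}
c(H_i)=\sh(S_i,O).
\end{equation}
For $e\in H_i$, let $W_e\subseteq S_i\setminus O$ be the set of vertices below $e$.

Let $X_i=S_i\cup O$. Set $a_{k+1}=0$ on $X_{k+1}=O$, and for $i=k,\dots,1$ define
\begin{equation}\label{eq:togo}
a_i(v)=\min_{v'\in X_{i+1}}\bigl\{\delta_{(i)}c(v,v')+a_{i+1}(v')\bigr\}\qquad(v\in X_i).
\end{equation}
This is the cost per unit of carrying demand from $v$ through the remaining levels on full cables. It is zero on $O$.

\textsc{Install} then runs $k$ rounds. At the start of round $i$, the undelivered demand is a vector $m_i\geq0$ on $S_i\setminus O$, where $m_1$ is the restriction of $q$ to $J\setminus O$. With $Q=Q_{(i)}$, the round has two steps.
\begin{enumerate}
\item Compute an optimal extreme point $m'$ of the LP
\begin{equation}\label{eq:round}
\min\Bigl\{\sum_{v\in S_i\setminus O}a_i(v)m'(v)\ \Big|\ m'\geq0,\ \ \Bigl\lfloor\tfrac{m_i(W_e)}{Q}\Bigr\rfloor\leq\tfrac{m'(W_e)}{Q}\leq\Bigl\lceil\tfrac{m_i(W_e)}{Q}\Bigr\rceil\ \text{ for all }e\in H_i\Bigr\}.
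\end{equation}
Install one cable of the $i$-th type on each $e\in H_i$, and send the signed amount $m_i(W_e)-m'(W_e)$ over it towards the root.
\item For each $v\in S_i\setminus O$, let $v'$ attain the minimum in \eqref{eq:togo}. Send $m'(v)$ from $v$ to $v'$ on $m'(v)/Q$ new cables of the $i$-th type; no cable is needed if $v'=v$. The amounts that arrive outside $O$ form $m_{i+1}$.
\end{enumerate}

Algorithm~\ref{alg:one} summarizes the whole procedure.

\begin{algorithm}[ht]
\small
\caption{\textsc{Alg.1}: A randomized $25.4$-approximation algorithm for the BBFLP}\label{alg:one}
\textbf{Input:} An instance of the BBFLP.\\
\textbf{Output:} A set of open sites and a network for it.
\begin{algorithmic}[1]
\For{each list in $\mathcal{L}$}
\State Sample $S_2,\dots,S_k$, and form $\Phi$ as in \eqref{eq:phi}.
\State Find $y\geq0$ with $y(D)\geq1$ that minimizes $12\sum_uf_uy_u+\widehat\Phi(y)$.\label{line:lp}
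\State Run \textsc{Open} on $y$ to get $O$, and run \textsc{Install} to get a network for $O$.
\EndFor
\State \Return the cheapest solution found.
\end{algorithmic}
\end{algorithm}

\subsection{The Analysis}
We begin with the threshold comparison. Note that the values $\ell_S(v)$ in it do not depend on $O$.

\begin{lemma}\label{lem:threshold}
For all $S\subseteq V$ and all nonempty $O\subseteq D$, we have $\st(S,O)\leq\sh(S,O)\leq2\,\st(S,O)$.
\end{lemma}
\begin{proof}
The construction that gives \eqref{eq:forest} works for any $S$, and proves the first inequality.

For the second, take a cheapest forest that connects $S$ to $O$. Let $T$ be one of its trees, possibly a single vertex, such that $S_T=S\cap V(T)$ is nonempty. Let $o$ be a vertex of $O$ in $T$, and let $v^*$ maximize $\ell_S$ over $S_T$.

Double all edges of $T$ except those on the path from $o$ to $v^*$. The result is traversed by a walk from $o$ to $v^*$ that visits all of $T$. Shortcutting this walk gives a path $P$ with vertex set $S_T$ and
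\[
c(P)\leq2c(T)-c(v^*,O).
\]

Fix $\tau\geq0$, and let $n_\tau$ be the number of edges of $P$ that cost more than $\tau$. Deleting them cuts $P$ into $n_\tau+1$ pieces, each of which lies in one component of $G_\tau[S]$. By Property~\ref{prop:rep}, at most $n_\tau+1$ vertices of $S_T$ have $\ell_S(v)>\tau$. If there is any such vertex, then $v^*$ is one of them. Therefore
\[
\bigl|\{v\in S_T\setminus\{v^*\}\mid\ell_S(v)>\tau\}\bigr|\leq n_\tau .
\]
Integrating over $\tau$ gives $\sum_{v\in S_T\setminus\{v^*\}}\ell_S(v)\leq c(P)$. The vertices of $S_T$ thus contribute at most $c(P)+c(v^*,O)\leq2c(T)$ to $\sh(S,O)$. Summing over the trees proves the lemma.
\end{proof}

The next lemma shows that $\Phi$ never underestimates the cable cost. It holds for every outcome of the sampling, so $O$ may depend on that outcome.

\begin{lemma}\label{lem:install}
For any list, any sets $S_2,\dots,S_k\subseteq J$, and any nonempty $O\subseteq D$, \textsc{Install} computes in polynomial time a network for $O$ of cost at most $\Phi(O)$.
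\end{lemma}
\begin{proof}
The feasible region of \eqref{eq:round} contains $m_i$. It is bounded, because every vertex of $S_i\setminus O$ lies in some $W_e$. The sets $W_e$ form a laminar family, so the constraint matrix is totally unimodular \citep{Sch03}. Hence $m'/Q$ is integral, and step~2 is well defined. In step~1, the amount sent over each edge has absolute value at most $Q$, so one cable suffices.

Extend each $m_i$ by zero to $V\setminus O$. In round $i$, step~1 gives a vertex $v\in S_i\setminus O$ a net outflow of $m_i(v)-m'(v)$. After step~2, the net outflow in this round is $m_i(v)-m_{i+1}(v)$ at every $v\notin O$. Since $X_{k+1}=O$, we have $m_{k+1}=0$. Over all rounds, each customer $v\notin O$ therefore has net outflow $q_v$, and flow is conserved at all other vertices outside $O$. Contracting $O$ and decomposing the flow into paths and cycles shows that all demands can be routed to $O$.

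By \eqref{eq:forest}, the cables of step~1 cost $\sum_{i=1}^kb_i\,\sh(S_i,O)$ in total. Let $A_i=\sum_va_i(v)m_i(v)$. By \eqref{eq:togo}, step~2 of round $i$ costs
\[
\sum_v\delta_{(i)}c(v,v')\,m'(v)=\sum_va_i(v)m'(v)-A_{i+1}\leq A_i-A_{i+1},
\]
where the inequality holds because $m_i$ is feasible for \eqref{eq:round}. So all cables of step~2 cost at most $A_1\leq\sum_{v\in J}q_va_1(v)$.

To bound $a_1(v)$, let $v_i$ be a vertex of $X_i$ nearest to $v$, with $v_1=v$. Using $v_2,\dots,v_{k+1}$ in \eqref{eq:togo} and applying the triangle inequality, we get
\[
a_1(v)\leq\sum_{i=1}^k\delta_{(i)}\bigl(c(v,X_i)+c(v,X_{i+1})\bigr)=\sum_{i=2}^{k+1}r_i\,c(v,X_i).
\]
As $c(v,X_i)=\min\{c(v,S_i),c(v,O)\}$, the total cost is at most $\Phi(O)$. Each round solves one LP of polynomial size, and the numbers of cables are recorded in binary.
\end{proof}

We now bound $\Phi$ from above. Let $\beta=\frac{3}{\ln3}+\frac{5}{\ln4}<6.338$.

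\begin{lemma}\label{lem:list}
There is a probability distribution on $\mathcal{L}$ with $\EE[U_j]\leq\beta\sigma_j$ for every type $j$. Consequently, for any $w_1,\dots,w_K\geq0$, some list in $\mathcal{L}$ satisfies $\sum_jw_jU_j\leq\beta\sum_jw_j\sigma_j$.
\end{lemma}
\begin{proof}
Let $s=3^\theta$ and $t=4^{\theta'}$, where $\theta$ and $\theta'$ are uniform in $[0,1)$. Then $\EE[\bar\sigma_j]=2\sigma_j/\ln3$ and $\EE[\bar\delta_j]=3\delta_j/\ln4$.

The resulting list belongs to $\mathcal{L}$. Indeed, multiplying $s$ by $\max_j\sigma_j/\bar\sigma_j$ multiplies every $\bar\sigma_j$ by this same factor and makes the grid pass through some $\sigma_j$. The same applies to $t$, and the list depends only on comparisons between rounded values.

Along the list, $\bar\sigma$ grows by a factor of at least $3$ in each step, and $\bar\delta$ falls by a factor of at least $4$. By the deletion rule and transitivity, each type $j$ has a position $h$ in the list with $\bar\sigma_{(h)}\leq\bar\sigma_j$ and $\bar\delta_{(h)}\leq\bar\delta_j$. We use the buying price on levels $1,\dots,h$ and the renting price on the others:
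\[
U_j\leq\sum_{i=1}^h\sigma_{(i)}+Q_j\Bigl(\delta_{(h)}+2\sum_{i=h+1}^k\delta_{(i)}\Bigr)\leq\frac32\,\bar\sigma_j+\frac53\,Q_j\bar\delta_j .
\]
Since $Q_j\delta_j=\sigma_j$, the right-hand side has expectation $\beta\sigma_j$.
\end{proof}

\begin{lemma}\label{lem:sample}
Fix a list, a nonempty set $O\subseteq D$, and a network for $O$. Let $w_j$ be the total length of the cables of type $j$ in this network. Then $\EE[\Phi(O)]\leq4\sum_jw_jU_j$.
\end{lemma}
\begin{proof}
We show that level $i$ contributes at most $4\sum_jw_j\min\{b_i,r_iQ_j\}$ in expectation.

View the cables as parallel edges, and decompose a feasible flow into simple paths from the customers to $O$. Independently of the sampling, each customer $v$ picks one of its paths, $P_v$, with probability proportional to the amount on it. For every cable $e$ of type $j$,
\begin{equation}\label{eq:load}
\sum_{v\in J}q_v\Pr[e\in P_v]\leq Q_j .
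\end{equation}

The network connects $J$ to $O$, so level $1$ contributes at most $2b_1\sum_jw_j$ by Lemma~\ref{lem:threshold}. By \eqref{eq:load}, level $k+1$ contributes $r_{k+1}\sum_vq_vc(v,O)\leq r_{k+1}\sum_jw_jQ_j$.

Now let $2\leq i\leq k$. The paths $P_v$ with $v\in S_i$ connect $S_i$ to $O$. By \eqref{eq:load} and the union bound, they use a given cable of type $j$ with probability at most $\min\{1,p_iQ_j\}$. By Lemma~\ref{lem:threshold}, the buying part has expectation at most
\[
2b_i\,\EE[\st(S_i,O)]\leq2b_i\sum_jw_j\min\{1,p_iQ_j\}=2\sum_jw_j\min\{b_i,r_iQ_j\}.
\]

It remains to compare the renting part with the buying part. For every customer $v$ and every nondecreasing function $g:[0,\infty]\to\mathbb{R}_{\geq0}$ with $g(0)=0$, we claim that
\begin{equation}\label{eq:rent}
r_iq_v\,\EE\bigl[g(c(v,S_i))\bigr]\leq b_i\,\EE\bigl[\mathbf{1}_{v\in S_i}\cdot g(\ell_{S_i}(v))\bigr].
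\end{equation}
If $p_iq_v\geq1$, then $v\in S_i$ always, and the left-hand side is zero. Otherwise $r_iq_v=b_i\Pr[v\in S_i]$. Let $\nu=c(v,S_i\setminus\{v\})$. This variable is at least $c(v,S_i)$ and is independent of the event $v\in S_i$. So the left-hand side is at most $b_i\,\EE[\mathbf{1}_{v\in S_i}\cdot g(\nu)]$, and Property~\ref{prop:rep} gives \eqref{eq:rent}.

Apply \eqref{eq:rent} with $g(\kappa)=\min\{\kappa,c(v,O)\}$ and sum over $v$. This shows that the expected renting part is at most the expected buying part.
\end{proof}

Let $\eta=6e^{-10}<0.0003$.

\begin{lemma}\label{lem:open}
Given $y\geq0$ with $y(D)\geq1$, \textsc{Open} computes in deterministic polynomial time a nonempty set $O$ with $f(O)+\Phi(O)\leq12\sum_uf_uy_u+(1+\eta)\widehat\Phi(y)$.
\end{lemma}
\begin{proof}
The sets $N(v,\rho_v)$ of the selected customers are disjoint, and each has $y$-value at least $1/2$. Hence $f(O_1)\leq2\sum_uf_uy_u$. Also, $\EE[f(O_2)]\leq10\sum_uf_uy_u$.

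For every customer $v$, the set $N(v,\rho_v)$ meets $N(v',\rho_{v'})$ for some selected $v'$ with $\rho_{v'}\leq\rho_v$. So $c(v,O_1)\leq3\rho_v$. The integrand defining $g_v$ exceeds $1/2$ for $\tau<\rho_v$, and therefore
\[
\min\{\kappa,c(v,O_1)\}\leq3\min\{\kappa,\rho_v\}\leq6g_v(\kappa,y).
\]

If $y(N(v,\tau))=\mu$, then $O_2$ misses $N(v,\tau)$ with probability at most $e^{-10\mu}$. We have $e^{-10\mu}\leq(1-\mu)^++e^{-10}$, by convexity for $\mu\leq1$ and by monotonicity for $\mu>1$. Thus
\[
\EE\bigl[\min\{\kappa,c(v,O_1\cup O_2)\}\bigr]=\int_0^{\min\{\kappa,c(v,O_1)\}}\Pr[O_2\cap N(v,\tau)=\emptyset]\,d\tau\leq(1+\eta)\,g_v(\kappa,y).
\]
Summing over the terms of $\Phi$ proves the bound in expectation. The integral is a sum of at most $|D|+1$ terms, each given by a product of probabilities. All conditional expectations used by \textsc{Open} can therefore be computed exactly in polynomial time.
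\end{proof}

These lemmas combine into the main result.

\begin{theorem}\label{thm:main}
\textsc{Alg.1} is a randomized $25.4$-approximation algorithm for the BBFLP.
\end{theorem}
\begin{proof}
There are at most $K^2$ lists. By Lemmas~\ref{lem:install} and~\ref{lem:open}, each yields a feasible solution in polynomial time.

Let $O^*$ be the set of open sites in an optimal solution, and let $w_j$ be the total length of its cables of type $j$. Then $\opt=f(O^*)+\sum_jw_j\sigma_j$. Consider the list that Lemma~\ref{lem:list} provides for these lengths. By Lemma~\ref{lem:sample}, $\EE[\Phi(O^*)]\leq4\beta\sum_jw_j\sigma_j$.

The indicator vector of $O^*$ is feasible in line~\ref{line:lp}. By Lemmas~\ref{lem:install} and~\ref{lem:open}, the solution for this list costs at most
\[
f(O)+\Phi(O)\leq(1+\eta)\bigl(12f(O^*)+\Phi(O^*)\bigr).
\]
Since $12\leq4\beta$, its expected cost is at most $4\beta(1+\eta)\cdot\opt\leq25.4\cdot\opt$.
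\end{proof}

\subsection{An Application to Constrained Facility Sets}
Lemmas~\ref{lem:threshold}--\ref{lem:sample} do not involve the opening costs. They show that the cable cost is, up to a constant factor, a sum of separate costs of the customers.

\begin{theorem}\label{thm:structure}
For every instance, there are nondecreasing concave functions $\psi_v$, one for each $v\in J$, such that every nonempty $O\subseteq D$ satisfies
\[
\net(O)\leq\sum_{v\in J}\psi_v(c(v,O))\leq4\beta\cdot\net(O).
\]
\end{theorem}
\begin{proof}
Draw a list as in Lemma~\ref{lem:list}, and then draw the sets $S_i$. Let $\psi_v(x)$ be the expected sum of $\omega\min\{\kappa,x\}$ over the terms of $\Phi$ that belong to $v$. This function is nondecreasing and concave, and $\sum_v\psi_v(c(v,O))=\EE[\Phi(O)]$. The lower bound follows from Lemma~\ref{lem:install}, and the upper bound from Lemmas~\ref{lem:list} and~\ref{lem:sample}.
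\end{proof}

In the \emph{matroid BBFLP}, the set $O$ must also be independent in a given matroid on $D$. A uniform matroid expresses a bound on the number of facilities. We use the $24$-approximation algorithm of \citet{Swa16} for matroid median with penalties. That problem asks for an independent set $O$ minimizing $f(O)$ plus a sum of terms $\omega\min\{\kappa,c(v,O)\}$.

\begin{theorem}\label{thm:matroid}
The matroid BBFLP has a randomized $609$-approximation algorithm.
\end{theorem}
\begin{proof}
In \textsc{Alg.1}, obtain $O$ by applying the algorithm of \citet{Swa16} to $f+\Phi$. Infinite caps are replaced by a number that exceeds all distances and is so large that the empty set is not a $24$-approximate solution. Then $O$ is nonempty and independent, and $f(O)+\Phi(O)\leq24(f(O^*)+\Phi(O^*))$ for an optimal independent set $O^*$. As in the proof of Theorem~\ref{thm:main}, some list gives expected cost at most $96\beta<609$ times the optimum.
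\end{proof}

\section{A Deterministic LP-Based Approximation Algorithm}\label{sec:det}
\textsc{Alg.1} samples the sets $S_i$ because they must suit the unknown set $O^*$. We now replace $O^*$ by an LP solution, which can be computed, and choose the sets deterministically.

\subsection{The Algorithm}
In the following relaxation, $y_u$ indicates that site $u$ is open, and $z_{e,j}$ counts the cables of type $j$ on edge $e$. The variable $h^v_{e,j}$ is the fraction of the demand of $v$ that uses these cables.
\begin{equation}\label{eq:lp}
\begin{aligned}
\min\quad&\sum_{u\in D}f_uy_u+\sum_{e,j}\sigma_jc(e)z_{e,j}\\
\text{s.t.}\quad&\sum_{e\in\partial W}\sum_jh^v_{e,j}+y(W\cap D)\geq1&&\text{for all }v\in J\text{ and }W\subseteq V\text{ with }v\in W,\\
&h^v_{e,j}\leq z_{e,j}&&\text{for all }v,e,j,\\
&\sum_{v\in J}q_vh^v_{e,j}\leq Q_jz_{e,j}&&\text{for all }e,j,\\
&y,z,h\geq0.
\end{aligned}
\end{equation}
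Every solution of the BBFLP gives a feasible point of the same cost, by decomposing its flow into simple paths. The first family of constraints can be separated by minimum cut computations, so the LP is solvable in polynomial time. Taking $W=V$ shows that $y(D)\geq1$.

Fix an optimal point $(y,z,h)$, and let $w_j=\sum_ec(e)z_{e,j}$. Given a list, a level $2\leq i\leq k$, and a set $S\subseteq J$, define
\[
x^{i,S}_e=\sum_{j:\,p_iQ_j\geq1}z_{e,j}+\sum_{j:\,p_iQ_j<1}\ \sum_{v\in S}h^v_{e,j},
\qquad
Z_i(S)=4b_i\,c(x^{i,S})+r_i\sum_{v\in J}q_v\,g_v(c(v,S),2y).
\]
We will see that $Z_i(S_i)$ bounds the contribution of level $i$ to $\widehat\Phi(2y)$. \textsc{Alg.2}, given in Algorithm~\ref{alg:two}, uses it to guide the choice of $S_i$.

\begin{algorithm}[ht]
\small
\caption{\textsc{Alg.2}: A deterministic $51$-approximation algorithm for the BBFLP}\label{alg:two}
\textbf{Input:} An instance of the BBFLP.\\
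\textbf{Output:} A set of open sites and a network for it.
\begin{algorithmic}[1]
\State Solve \eqref{eq:lp}, and choose a list in $\mathcal{L}$ that minimizes $\sum_jw_jU_j$.
\For{$i=2,\dots,k$}
\State Starting from the distribution of $S_i$ in \textsc{Alg.1}, decide the customers one at a time so that the conditional expectation of $Z_i(S_i)$ never increases.
\EndFor
\State Form $\Phi$ as in \eqref{eq:phi}, and run \textsc{Open} on $2y$ to get $O$.
\State \Return $O$ and the network computed by \textsc{Install}.
\end{algorithmic}
\end{algorithm}

\subsection{The Analysis}
We need a fractional form of Lemma~\ref{lem:threshold}. Its proof uses a theorem of \citet{GW95}: for any nonnegative edge costs, some Steiner tree costs at most twice the value of the undirected cut relaxation.

\begin{lemma}\label{lem:frac}
Let $S\subseteq J$, and let $x\in\mathbb{R}^E_{\geq0}$ satisfy $x(\partial W)+y(W\cap D)\geq1$ for every $W\subseteq V$ that meets $S$. Then $\sum_{v\in S}g_v(\ell_S(v),2y)\leq4c(x)$.
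\end{lemma}
\begin{proof}
We may assume that $S\neq\emptyset$. Add a vertex $o^*$, and join it to each site $u$ by an edge of value $y_u$. Then $(x,y)$ is feasible for the cut relaxation of the Steiner tree problem with terminals $S\cup\{o^*\}$.

The vector $2(x,y)$ dominates a convex combination of incidence vectors of Steiner trees. Otherwise, a separating hyperplane would give nonnegative costs under which every Steiner tree costs more than twice as much as $(x,y)$, contrary to the theorem above (see also \citealp{CV02}).

Draw a tree from this combination, and let $O$ be the set of neighbors of $o^*$ in it. The other edges of the tree connect $S$ to $O$, so $\EE[\st(S,O)]\leq2c(x)$. Moreover, $\Pr[u\in O]\leq2y_u$ for each site $u$, which implies
\[
\Pr[c(v,O)>\tau]\geq\bigl(1-2y(N(v,\tau))\bigr)^+ .
\]
Integrate over $0\leq\tau<\ell_S(v)$ and sum over $v\in S$. With Lemma~\ref{lem:threshold}, this gives
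\[
\sum_{v\in S}g_v(\ell_S(v),2y)\leq\EE[\sh(S,O)]\leq2\,\EE[\st(S,O)]\leq4c(x).\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:det}
\textsc{Alg.2} finds the sets $S_i$ in polynomial time, and they satisfy $\widehat\Phi(2y)\leq8\sum_jw_jU_j$.
\end{lemma}
\begin{proof}
We again treat the levels separately. For level $1$, apply Lemma~\ref{lem:frac} with $S=J$ and $x_e=\sum_jz_{e,j}$. The contribution is at most $4b_1\sum_jw_j$.

For level $k+1$, apply Lemma~\ref{lem:frac} with $S=\{v\}$ and $x_e=\sum_jh^v_{e,j}$. This gives $g_v(\infty,2y)\leq4\sum_{e,j}c(e)h^v_{e,j}$. By the third family of constraints in \eqref{eq:lp}, the contribution is at most $4r_{k+1}\sum_jw_jQ_j$.

Let $2\leq i\leq k$. For each $v\in S$, we have $x^{i,S}_e\geq\sum_jh^v_{e,j}$. So Lemma~\ref{lem:frac} applies to $x^{i,S}$, and
\begin{equation}\label{eq:buyfrac}
b_i\sum_{v\in S}g_v(\ell_S(v),2y)\leq4b_i\,c(x^{i,S})\qquad\text{for all }S\subseteq J .
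\end{equation}
Hence level $i$ contributes at most $Z_i(S_i)$.

Suppose that $S$ is sampled as in \textsc{Alg.1}. Then $\Pr[v\in S]\leq p_iq_v$, and the third family of constraints gives
\[
\EE[c(x^{i,S})]\leq\sum_jw_j\min\{1,p_iQ_j\}.
\]
By \eqref{eq:rent} with $g=g_v(\cdot,2y)$ and by \eqref{eq:buyfrac}, the second term of $Z_i(S)$ has expectation at most that of the first. Thus $\EE[Z_i(S)]\leq8\sum_jw_j\min\{b_i,r_iQ_j\}$, and the chosen set $S_i$ satisfies the same bound.

For the running time, note that $c(x^{i,S})$ is affine in the indicator vector of $S$. The distribution of $c(v,S)$ is obtained by sorting the customers by their distance from $v$. Both facts remain true after some choices are fixed, so the conditional expectations can be computed exactly in polynomial time.
\end{proof}

\begin{theorem}\label{thm:det}
\textsc{Alg.2} is a deterministic $51$-approximation algorithm for the BBFLP, and the integrality gap of \eqref{eq:lp} is at most $51$.
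\end{theorem}
\begin{proof}
All steps run in deterministic polynomial time. By Lemmas~\ref{lem:list} and~\ref{lem:det}, $\widehat\Phi(2y)\leq8\beta\sum_jw_j\sigma_j$. By Lemmas~\ref{lem:install} and~\ref{lem:open}, the output is feasible and costs at most
\[
24\sum_{u\in D}f_uy_u+8\beta(1+\eta)\sum_jw_j\sigma_j .
\]
Since $8\beta(1+\eta)<51$, this is at most $51$ times the value of \eqref{eq:lp}, which in turn is at most $\opt$.
\end{proof}

\end{document}
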